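\documentclass[11pt,letterpaper]{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator*{\avg}{avg}

\title{Holomorphic Anosov maps of tori and expansion on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact complex manifold which is homeomorphic to a torus and carries a holomorphic Anosov map, invertible or not, is a complex torus, and that the map is affine. This settles Ghys's conjecture for tori and their finite quotients. We also extend the classification of holomorphic expanding maps, on arbitrary compact complex manifolds, to covering maps that expand only on average.
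\end{abstract}

\maketitle

\section{Introduction}

A local diffeomorphism $f$ of a closed connected Riemannian manifold is an \emph{Anosov map} if its lift $F$ to the universal cover has an invariant splitting $E^s\oplus E^u$ of the tangent bundle such that $DF$ uniformly contracts $E^s$ and uniformly expands $E^u$. Expanding maps are the case $E^s=0$, and Anosov diffeomorphisms are the invertible case.

Expanding maps were classified up to topological conjugacy by Shub, Franks and Gromov \cite{Shu,Fra,Gro}. Zhang \cite{Zh3} recently obtained the holomorphic classification: \emph{a holomorphic expanding map of a compact connected complex manifold is biholomorphically conjugate to an affine expanding endomorphism of a complex infra-nilmanifold.} Here the complex structure of the model comes from a left-invariant one on the nilpotent group.

The corresponding statement for Anosov diffeomorphisms is a conjecture of Ghys, who proved it for surfaces \cite{Ghy}. It is known for projective manifolds with holomorphic $E^s$ and $E^u$ \cite{Can}, for maps bi-Lipschitz conjugate to affine ones \cite{Zh1}, and when $E^s$ or $E^u$ has complex rank one \cite{Zh2}. It has remained open even for manifolds diffeomorphic to a torus, because real tori carry non-K\"ahler complex structures \cite{Cat}. Whether such a structure can be preserved by an Anosov diffeomorphism is asked in \cite{Zh1,Zh2}, and is ruled out in \cite[Theorem~1.2]{Zh2} when both $E^s$ and $E^u$ are holomorphic.

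We weaken the expansion hypothesis of \cite{Zh3} in two ways. The first theorem allows contracting directions and answers the question above.

\begin{mainthm}\label{thm:A}
Let $f\colon X\to X$ be a holomorphic Anosov map of a compact connected complex manifold of dimension $n$. Suppose that a finite cover of $X$ is homeomorphic to a torus. Then $X$ is the quotient of a complex torus by a finite group acting freely, and $f$ lifts to a complex affine map of $\C^n$. If $X$ is homeomorphic to a torus, then it is a complex torus.
\end{mainthm}

No K\"ahler, regularity or irreducibility assumption is made. For non-invertible maps, even a topological conjugacy to an affine map is part of the conclusion; smooth Anosov maps of tori usually have none. We do not treat Anosov maps with $E^s\neq0$ on non-abelian nilmanifolds.

The second theorem has no topological hypothesis and contains the theorem of \cite{Zh3}.

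\begin{mainthm}\label{thm:B}
Let $f\colon X\to X$ be a holomorphic covering map of degree $d$ of a compact connected Hermitian manifold. Suppose that
\begin{equation}\label{eq:average}
 \liminf_{m\to\infty}\int_X\frac1{d^m}\sum_{y\in f^{-m}(x)}\|(D_yf^m)^{-1}\|^2\,d\mathrm{vol}(x)=0.
\end{equation}
Then $f$ is biholomorphically conjugate to an affine expanding endomorphism of a complex infra-nilmanifold.
\end{mainthm}

If $\omega$ is the Hermitian form and $n=\dim X$, then \eqref{eq:average} says that $d^{-m}\int_X(f^m)^*\omega^{n-1}\wedge\omega$ has lower limit zero. In particular, it holds when the topological degree is dominant. For related results in the K\"ahler category, see \cite{Zho}. For smooth maps \eqref{eq:average} does not imply expansion: it holds for every circle covering of degree two with $f'\geq1$.

The proof of Theorem~\ref{thm:A} has three steps. First, we regard stable and unstable leaves as $\db$-closed currents on the universal cover. Their intersection numbers are functions on $\pi_1(X)$, whose Fourier transforms are supported on the characters with nonzero twisted Dolbeault cohomology. Second, hyperbolicity confines these characters to finitely many cosets of proper subtori. Third, this constraint forces a subtorus of the topological model to act holomorphically. We show that the maximal such subtorus is complex, divide by it, and use induction.

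The aim of producing holomorphic translations, and the use of limits of conjugated deck transformations, come from \cite{Zh2,Zh3}. The twisted cohomology is studied by Floquet theory \cite{Kuc}, in the spirit of generic vanishing \cite{GL}. Other borrowed ideas are credited where they occur.

\section{Proof of Theorem \ref{thm:A}}

It suffices to show that some finite cover of $X$ is a complex torus. Indeed, the subgroup of $\pi_1(X)$ generated by $r$th powers has finite index, is preserved by all endomorphisms, and lies in any given finite-index subgroup for suitable $r$. Both $f$ and the deck transformations act on the corresponding cover, and holomorphic self-maps of complex tori are affine. If $\pi_1(X)$ is abelian, the deck transformations commute with a lattice and so are translations.

We may therefore pass to finite covers and to iterates of $f$. Assume that $X$ is homeomorphic to a torus and $n\geq1$. We argue by induction on $n$.

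\subsection{Intersections of leaves}
Let $\Gamma=\pi_1(X)$, written additively, and $V=\Gamma\otimes\R$. Let $F\colon\wt X\to\wt X$ lift $f$, and let $A=f_*$. We use the following form of the Franks--Manning theorem \cite{Fra,Man}, which holds for topological Anosov covering maps of tori \cite[8.1.1, 8.2.1 and 8.4.2]{AH}. The map $A$ is hyperbolic, and there is a homeomorphism $H\colon\wt X\to V$ with $HF=AH$ such that $H$ and $H^{-1}$ are uniformly continuous and
\[
 \beta(\gamma,x):=H(\gamma x)-H(x)-\gamma
\]
is bounded on $\Gamma\times\wt X$.

Write $v=v^u+v^s\in V^u\oplus V^s$ for the hyperbolic splitting. Fix $\theta<1$ larger than the contraction rates of $DF^{\pm1}$ and $A^{\pm1}$. Since $\beta(A\gamma,Fx)=A\beta(\gamma,x)$, we have
\begin{equation}\label{eq:beta}
 \beta(\gamma,x)\in V^s,\qquad |\beta(\gamma,x)|\leq C\theta^m\quad\text{for }\gamma\in A^m\Gamma.
\end{equation}
In particular, $\beta=0$ if $f$ is invertible. The stable and unstable leaves are complex submanifolds, and $H$ maps them to cosets of $V^s$ and $V^u$. By uniform continuity, the intersection of a leaf with a unit ball has bounded volume, and $H^{-1}$ is H\"older along these cosets.

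Let $W^u,W^s$ be the leaves through $p=H^{-1}(0)$, and let $k,l$ be their complex dimensions. By the Poincar\'e--Dulac theorem \cite[Appendix]{RR}, there is a biholomorphism $z\colon W^u\to\C^k$ with $z(p)=0$ in which the iterates of $F$ are polynomial of bounded degree. Put $\cA^u=\C[z_1,\dots,z_k]$, and define $\cA^s$ likewise. The functions $z_i\circ F^m$ span a finite-dimensional space on which $F^{-1}$ has spectral radius less than one. Hence $\log(2+|z|)$ and $\log(2+|H|)$ are comparable on $W^u$, as both measure the time needed to reach a neighborhood of $p$. Thus $\cA^u$ is the algebra of holomorphic functions with polynomial growth in $|H|$, and those with a given order of growth form a finite-dimensional space.

Let $\cA^u_\Lambda$ be the sum of the generalized eigenspaces of $F^*$ in $\cA^u$ with eigenvalues of modulus less than $\Lambda$. If $\Lambda\theta^e<1$, it maps isomorphically onto the corresponding subspace of the jet space $\mathcal O_{W^u,p}/\mathfrak m^e$.

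Next we choose a holomorphic vector bundle $\cE$ with $f^*\cE\simeq\cE$, and holomorphic sections
\[
 \eta\in H^0(W^u,\cE^*\otimes K_{W^u}),\qquad \sigma\in H^0(W^s,\cE\otimes\det N_{W^s}),
\]
where $N$ denotes the normal bundle.

If $f$ is not invertible, take $\cE=\bigwedge^kT^*X$. Let $\eta$ be the restriction map $\cE\to K_{W^u}$, and let $\sigma$ be the inclusion $\det N_{W^s}^*\to\cE$.

If $f$ is invertible, take a square root $\cE$ of $K_X$. One exists because $w_2(X)=0$, and there are finitely many. After passing to an iterate, we have an isomorphism $f^*\cE\simeq\cE$ whose square is the natural one. Let $\eta,\sigma$ be nowhere vanishing holomorphic eigensections of $F$ with $\langle\eta,\sigma\rangle(p)=1$. They are given near $p$ by a convergent infinite product and extend by the eigenvalue equation. This equation also shows that $|\eta|^{\pm1}$ and $|\sigma|^{\pm1}$ grow at most polynomially.

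For $\gamma\in\Gamma$, the leaves $W^u$ and $\gamma W^s$ meet transversally at the single point $x_\gamma=H^{-1}(\gamma^u)$. Put $y_\gamma=(-\gamma)x_\gamma\in W^s$. Identifying $N_{\gamma W^s}$ with $TW^u$ at $x_\gamma$, define
\[
 j(\gamma)=\langle\eta,\gamma_*\sigma\rangle(x_\gamma),\qquad
 a_{\phi,\psi}(\gamma)=j(\gamma)\,\phi(x_\gamma)\,\psi(y_\gamma)
 \qquad(\phi\in\cA^u,\ \psi\in\cA^s).
\]
The function $j$ has no zeros and $j\circ A=j$. In the non-invertible case $j=1$.

Let $\wh\Gamma$ be the torus of unitary characters of $\Gamma$, and put $B\rho=\rho\circ A$. A function $a$ of polynomial growth on $\Gamma$ determines a distribution $\wh a$ on $\wh\Gamma$ by $\langle\wh a,\rho(\gamma)\rangle=a(\gamma)$. Multiplying $\wh a$ by a smooth function $\sum c_\delta\rho(\delta)$ replaces $a$ by $\sum c_\delta\,a(\cdot+\delta)$. If $\wh a$ is supported on the annihilator $\Gamma'^\perp$ of a subgroup $\Gamma'$, then $a$ is polynomial on each coset of $\Gamma'$, of degree at most its order of growth.

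\subsection{Twisted cohomology}
Let $\Omega_\rho$ be the complex of smooth $\cE$-valued $(0,*)$-forms $\alpha$ on $\wt X$ with $\gamma_*\alpha=\rho(\gamma)\alpha$ for all $\gamma$. Let $h^q(\rho)$ be the dimension of its $q$th $\db$-cohomology. These functions are upper semicontinuous, hence bounded. Set
\[
 \Sigma=\{\rho\in\wh\Gamma: h^q(\rho)\neq0\text{ for some }q\}.
\]
Pullback gives an isomorphism of complexes
\begin{equation}\label{eq:pullback}
 F^*\colon\bigoplus_{B\rho'=\rho}\Omega_{\rho'}\longrightarrow\Omega_\rho.
\end{equation}
Hence $B\Sigma=\Sigma$, and the fibers of $B^m|_\Sigma$ have cardinality bounded independently of $m$.

\begin{lemma}\label{lem:annihilator}
There is a real-analytic function $c$ on $\wh\Gamma$ with zero set $\Sigma$ such that $c\,\wh a_{\phi,\psi}=0$ for all $\phi,\psi$.
\end{lemma}

\begin{proof}
Let $H_0\colon\wt X\to V$ be smooth and $\Gamma$-equivariant. Multiplication by the functions $e^{i\xi\circ H_0}$, $\xi\in V^*$, identifies the spaces $\Omega_\rho$ locally in $\rho$. The Dolbeault Laplacians $\Box_\rho$ then form an analytic family with fixed principal symbol. The Fredholm determinant
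\[
 c(\rho)=\det\bigl(1-(1+\Box_\rho)^{-n-1}\bigr)=\sum_\delta c_\delta\,\rho(\delta)
\]
is analytic and vanishes exactly on $\Sigma$. We may assume $c\not\equiv0$. Locally, $c$ is a unit times the determinant of $\Box_\rho$ on its finite-dimensional spectral subspace near zero. By Cramer's rule, $c(\rho)\Box_\rho^{-1}$ extends analytically across $\Sigma$, as an operator on every Sobolev space. For a compactly supported form $\alpha$ on $\wt X$, put
\[
 \mathcal K\alpha=\int_{\wh\Gamma}c(\rho)\,\db^*\Box_\rho^{-1}\Bigl(\sum_\gamma\rho(\gamma)^{-1}\gamma_*\alpha\Bigr)d\rho.
\]
Then
\begin{equation}\label{eq:homotopy}
 \db\mathcal K+\mathcal K\db=\sum_\delta c_\delta\,\delta_*.
\end{equation}
The operator $\mathcal K$ commutes with $\Gamma$. Smoothness in $\rho$ shows that $\mathcal K\alpha$ and its derivatives decay faster than any power of the distance to the support of $\alpha$. Using a periodic partition of unity, we extend $\mathcal K$ and \eqref{eq:homotopy} to forms all of whose derivatives grow polynomially.

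The section $\psi\sigma$ defines a $\db$-closed $\cE$-valued $(0,k)$-current $[\psi\sigma]$. If locally $W^s=\{w=0\}$ and $\psi\sigma=g\,\partial_{w_1}\wedge\dots\wedge\partial_{w_k}$, this current is $g\,\delta_0(w)\,d\bar w_1\wedge\dots\wedge d\bar w_k$. Choose a pseudodifferential operator $Q$ on $X$, with kernel supported near the diagonal, such that $1-\db Q-Q\db$ is smoothing, and lift it to $\wt X$. The form
\[
 \alpha=[\psi\sigma]-\db Q[\psi\sigma]
\]
is smooth and closed, has polynomially growing derivatives, and is supported within bounded distance of $W^s$.

The wave front set of $\gamma_*Q[\psi\sigma]$ is conormal to $\gamma W^s$. This current therefore restricts to $W^u$, where it has compact support. By Stokes' theorem,
\[
 \int_{W^u}\phi\eta\wedge\gamma_*\alpha=C_k\,a_{\phi,\psi}(\gamma)
\]
for a universal constant $C_k\neq0$. The distance from $x\in W^u$ to $\gamma W^s$ grows linearly in $|H(x)|$. Hence $\mathcal K\gamma_*\alpha$ and its derivatives decay rapidly along $W^u$. Since $W^u$ has polynomial volume growth, Stokes' theorem gives $\int_{W^u}\phi\eta\wedge\db\mathcal K\gamma_*\alpha=0$. By \eqref{eq:homotopy}, this says that $\sum c_\delta\,a_{\phi,\psi}(\gamma+\delta)=0$.
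\end{proof}

\begin{lemma}\label{lem:vanishing}
If $f$ is invertible, then $\Sigma\neq\wh\Gamma$.
\end{lemma}

\begin{proof}
By ergodicity of $B$, each $h^q$ equals a constant $r_q$ almost everywhere. Fix $q$. For $m\in\mathbb Z$, let $N_m(\rho)$ be the norm of $(F^m)^*\colon H^q(\Omega_\rho)\to H^q(\Omega_{B^m\rho})$, with respect to the $L^2$ norms of harmonic representatives. We claim that
\begin{equation}\label{eq:norm}
 \|N_m\|_{L^2(\wh\Gamma)}\leq C\theta^{m|q-k|}\qquad(m\geq0).
\end{equation}

Take a smooth compactly supported function $\chi$ with $\sum\gamma_*\chi=1$. For harmonic forms $\alpha\in\Omega_\rho$ and $\alpha'\in\Omega_{B^m\rho}$ of norm one,
\[
 \langle(F^m)^*\alpha,\alpha'\rangle=\sum_\gamma\rho(\gamma)^{-1}\int_{\wt X}\langle(F^m)^*\gamma_*(\chi\alpha),\chi\alpha'\rangle.
\]
The forms $\chi\alpha$ and $\chi\alpha'$ are bounded in every $C^r$ norm, uniformly in the characters. Using Fourier series in charts, we can expand them as $\sum\lambda_ie_i$. Here the $e_i$ are fixed forms with $|e_i|\leq1$, supported in a fixed compact set $D$, and $|\lambda_i|$ is bounded by a fixed summable sequence. By Minkowski's inequality and Parseval's identity, it suffices to bound $\sum_\gamma|I_\gamma|^2$, uniformly in $i,i'$, where
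\[
 I_\gamma=\int_{\wt X}\langle(F^m)^*\gamma_*e_i,e_{i'}\rangle.
\]

Let $\Delta$ and $\Delta^u$ be the moduli of the complex Jacobians of $DF^m$ and $DF^m|_{E^u}$. Put $D_\gamma=D\cap F^{-m}(\gamma D)$. Since $\|\bigwedge^qDF^m\|\leq C\theta^{m|q-k|}\Delta^u$ and $\cE^2=K_X$,
\[
 |I_\gamma|^2\leq C\theta^{2m|q-k|}\Bigl(\int_{D_\gamma}\Delta^u\Delta^{1/2}\Bigr)^2
 \leq C\theta^{2m|q-k|}\int_{D_\gamma}(\Delta^u)^2\int_{D_\gamma}\Delta.
\]
The function $(\Delta^u)^2$ is the real unstable Jacobian. Its integral over an unstable plaque of $D_\gamma$ is at most the volume of a leaf inside $\gamma D$, which is bounded. Absolute continuity of the unstable foliation, with bounded densities, gives $\int_{D_\gamma}(\Delta^u)^2\leq C$. The sets $D_\gamma$ have bounded overlap and $\int_X\Delta^2=\mathrm{vol}(X)$, so $\sum_\gamma\int_{D_\gamma}\Delta\leq C$. This proves \eqref{eq:norm}.

The same argument for $f^{-1}$ gives $\|N_{-m}\|_{L^2}\leq C\theta^{m|q-l|}$. If $r_q>0$, then $N_m(\rho)N_{-m}(B^m\rho)\geq1$ almost everywhere. Integrating, we get
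\[
 1\leq C\theta^{m(|q-k|+|q-l|)}\qquad\text{for all }m\geq0,
\]
so $q=k=l$. Thus at most one $r_q$ is nonzero. On the other hand, the Riemann--Roch formula of Atiyah and Singer gives
\[
 \sum_q(-1)^qr_q=\int_Xe^{-c_1(X)/2}\,\mathrm{Td}(X)=\wh A(X).
\]
This is zero, because rational Pontryagin classes are topological invariants \cite{Nov}. Hence every $r_q$ vanishes.
\end{proof}

By an \emph{analytic set} we mean the zero set of a real-analytic function on $\wh\Gamma$. Arbitrary intersections of such sets are analytic, each has finitely many irreducible components, and a proper analytic subset of an irreducible one has smaller dimension \cite{WB}. The next lemma is close to results of Zeghib \cite{Zeg} and Lawton \cite{Law}.

\begin{lemma}\label{lem:subtori}
Let $S$ be an analytic subset of $\Sigma$ with $BS=S$. Then $B$ permutes the irreducible components of $S$, and each of them is a torsion coset of a subtorus.
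\end{lemma}

\begin{proof}
The finite covering $B$ maps irreducible analytic sets to irreducible analytic sets, so it permutes the components. Passing to an iterate, assume that $S$ is irreducible of dimension $e$. Let $\nu$ be its $e$-dimensional volume, which is finite, and let $\pm\tau(x)$ be the unit tangent $e$-vector at a smooth point of dimension $e$. The map $B^m|_S$ is onto and has bounded fibers. By the area formula,
\[
 \sup_{m\in\mathbb Z}\int_S\|B^m\tau(x)\|\,d\nu(x)<\infty.
\]
By Fatou's lemma, $\tau(x)$ lies in the space of $e$-vectors whose full orbit is bounded. Choose a Euclidean norm $\|\cdot\|'$ on this space for which $B$ is an isometry. Then $B$ locally preserves the finite measure $\|\tau\|'\nu$. Being onto, it is almost everywhere bijective and measure preserving. So almost every $x$ is recurrent in both directions.

At such a point, $T_xS$ is a limit of subspaces $B^{m_i}T_xS$ with $m_i\to\infty$. It is therefore the sum of its stable and unstable parts. The Gauss map $[\tau]$ intertwines $B$ with an isometry, so recurrence forces its derivative at $x$ to vanish on both parts. Hence $[\tau]$ is locally constant, and $S$ contains an open piece of an $e$-dimensional affine subspace. By analyticity, $S$ contains the whole subspace and its closure, which is a coset of a subtorus. Irreducibility shows that $S$ equals this coset. It is a torsion coset because $B-1$ is an isogeny on the quotient torus.
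\end{proof}

\subsection{Equivariance of the conjugacy}

\begin{lemma}\label{lem:slab}
Let $\Gamma'\subset\Gamma$ be a subgroup with $A\Gamma'\subset\Gamma'$, and let $V'$ be its span. Then $V'^u+\Gamma'$ is dense in $V'$. Let $R(u,s)$ be a polynomial in $u\in V'^u$ with coefficients continuous in $s\in V'^s$. If $R$ is bounded on $\Gamma'\cap\{|s|\leq r\}$ for every $r$, then $R$ is independent of $u$. When $A\Gamma'=\Gamma'$, the same statements hold with $u$ and $s$ exchanged.
\end{lemma}

\begin{proof}
On the quotient of $V'$ by the rational hull of $V'^u$, the map $A$ is a contraction with nonzero integer determinant. This quotient is therefore zero, and $V'^u$ acts minimally on $V'/\Gamma'$. Consequently, for each nonempty open $O\subset V'^s$, the set $\{t^u:t\in\Gamma',\,t^s\in O\}$ is relatively dense in $V'^u$. So we can let $t^s$ tend to any given point while $t^u$ tends to infinity in any given direction. This shows that $R$ has no leading term of positive degree in $u$. For the last assertion, use $A^{-1}$.
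\end{proof}

Write $V=V_0\oplus V_1$, where $V_0$ is the rational invariant subspace corresponding to the eigenvalues of $A$ that are algebraic units, and $V_1$ corresponds to the others. Thus $V_1=0$ exactly when $f$ is invertible. Put $\Gamma_i=\Gamma\cap V_i$.

By Lemma~\ref{lem:subtori} and the bound on fibers, the components of $\Sigma$ are torsion cosets of subtori on which an iterate of $B$ is an automorphism. Such subtori annihilate $\Gamma_1$. Passing to a finite cover replaces $\Sigma$ by its image under restriction of characters. Replacing $\Gamma$ by $r\Gamma_0\oplus r\Gamma_1$ for a suitable $r$ when $V_1\neq0$, we may therefore assume that
\[
 \Gamma=\Gamma_0\oplus\Gamma_1,\qquad A\Gamma_0=\Gamma_0,\qquad \Sigma\subset\Gamma_1^\perp=\wh\Gamma_0.
\]
As in \cite{Zh3}, the group $\Gamma_\infty=\bigcup_mA^{-m}\Gamma$ acts biholomorphically on $\wt X$, with $A^{-m}\gamma$ acting as $F^{-m}\gamma F^m$. Its projections to $V^u$ and $V^s$ are dense.

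\begin{lemma}\label{lem:equivariant}
The map $H$ is $\Gamma_\infty$-equivariant.
\end{lemma}

\begin{proof}
We may assume that $f$ is not invertible, so that $j=1$. Lemma~\ref{lem:annihilator} shows that $\psi(y_{\gamma+t})$ is polynomial in $t\in\Gamma_1$, for every $\psi\in\cA^s$. Since $H(y_{\gamma+t})=-(\gamma+t)^s+O(1)$, Lemma~\ref{lem:slab} shows that it is a polynomial in $t^s$ alone.

Given $\gamma,\delta\in\Gamma$, apply the density statement of that lemma to $A^m\Gamma_1$. We obtain $t_m\in\Gamma_1$ with $t_m^s\to0$ and $\delta-\gamma-t_m\in A^m\Gamma$. Then $y_{\gamma+t_m}\to y_\gamma$, and \eqref{eq:beta} gives
\[
 H(\delta y_\gamma)=\lim_mH\bigl((\delta-\gamma-t_m)x_{\gamma+t_m}\bigr)=\delta-\gamma^s.
\]
Thus the points $y_\gamma$ are dense in $W^s$, and $\beta=0$ on $\Gamma\times W^s$. Define $\beta$ on $\Gamma_\infty\times\wt X$ by the same formula as before. Applying $F^{-m}$, we get $\beta=0$ on $\Gamma_\infty\times W^s$. The cocycle identity extends this to $\Gamma_\infty\times\Gamma_\infty W^s$, and $\Gamma_\infty W^s$ is dense in $\wt X$.
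\end{proof}

From now on we identify $\wt X$ with $V$ as a topological space. Then $F=A$ and
\[
 a_{\phi,\psi}(\gamma)=j(\gamma)\phi(\gamma^u)\psi(-\gamma^s).
\]
The holomorphic translations form a closed subgroup of $V$ that contains $\Gamma$ and is invariant under $A^{\pm1}$. Let $\ft$ be its identity component, and let $T=\ft/(\Gamma\cap\ft)$, a compact torus. The image of this subgroup in $V/\ft$ is a lattice preserved by $A^{\pm1}$. Hence $V_1\subset\ft$.

\subsection{Holomorphic translations}
We need two lemmas on homoclinic points. The first is a rank-one form of Parry's homoclinic representation \cite{Par}.

\begin{lemma}\label{lem:j}
Fix $\gamma\in\Gamma_0$. For $\delta\in\Gamma_0$ we have $j(\gamma+A^{-m}\delta)\to j(\gamma)j(\delta)$ as $m\to\infty$, and $|j(\gamma+A^{-m}\delta)|\leq C(1+|\delta|)^C$ uniformly in $m\geq0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is invertible. The action of $f$ on the H\"older line bundle $\mathcal L=\cE\otimes\det E^u$ has stable holonomies $P_{x,s}\colon\mathcal L_x\to\mathcal L_{x+s}$. They are equivariant and continuous in $(x,s)\in X\times V^s$. A continuous eigensection on $W^s$ is determined by its nonzero value at $p$, so $\sigma$ is holonomy invariant.

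Put $u_m=A^{-m}\delta^u$ and $\sigma_m=\sigma(-A^{-m}\delta^s)\in\mathcal L_{u_m}$. Then $\langle\eta(u_m),\sigma_m\rangle=j(\delta)$. Hence $\sigma_m\to j(\delta)\sigma(0)$ and $|\sigma_m|\leq C(1+|\delta|)^C$. Both assertions now follow from
\[
 j(\gamma+A^{-m}\delta)=\langle\eta(\gamma^u+u_m),P_{u_m,-\gamma^s}\,\sigma_m\rangle.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:approx}
Let $\phi\in\cA^u$, and let $\gamma\in\Gamma_0$ have sufficiently small stable part. There are $\Lambda>1$, finitely many $\Psi_i\in\cA^u$, and linear combinations $\phi_m$ of the $\Psi_i$ with coefficients $O(\Lambda^m)$ such that, for all $u\in V^u$,
\[
 \phi_m(\gamma^u+A^{-m}u)\to\phi(u),\qquad |\phi_m(\gamma^u+A^{-m}u)|\leq C(1+|u|)^C.
\]
\end{lemma}

\begin{proof}
Choose $\Lambda$ and $e$ with $\phi\in\cA^u_\Lambda$ and $\Lambda\theta^e<1$. Take holomorphic coordinates $(w_u,w_s)$ near $p$ with $W^s=\{w_u=0\}$ and $W^u=\{w_s=0\}$. Let $D\subset W^s$ be a small ball with $FD\Subset D$. Consider the Banach space of jets $\sum_{|\nu|<e}g_\nu(w_s)w_u^\nu$, with $g_\nu$ bounded and holomorphic on $D$. By Montel's theorem, $F^*$ is a compact operator on this space. Restriction to $W^u$ is an equivariant surjection onto $\mathcal O_{W^u,p}/\mathfrak m^e$.

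Take the generalized eigenspaces for the eigenvalues occurring in $\cA^u_\Lambda$, and choose representatives of a basis. We obtain a vector $\Phi$ of holomorphic functions near $p$ and a matrix $M$, with $\|M^i\|\leq C\Lambda^i$, such that
\[
 R:=\Phi\circ F-M\Phi\in(w_u)^e.
\]
The representatives can be chosen so that the entries of $\Phi|_{W^u}$ belong to $\cA^u_\Lambda$ and span it. Then the entries of $R|_{W^u}$ lie in $\cA^u_\Lambda\cap\mathfrak m^e=0$. Hence $|R|\leq C|w_s||w_u|^e$.

For small $u$, the orbit $q_i=-A^i\gamma^s+A^{i-m}u$, $0\leq i\leq m$, stays near $p$. It satisfies $|w_s(q_i)|\leq C\theta^i$ and $|w_u(q_i)|\leq C\theta^{m-i}$. Therefore
\[
 |\Phi(q_m)-M^m\Phi(q_0)|\leq C\sum_{i<m}(\Lambda\theta^e)^{m-i}\theta^i\longrightarrow0,
\]
while $q_m\to u$. The function $x\mapsto\Phi(x-\gamma)$ is holomorphic on $W^u$ near $\gamma^u$. Let $\Psi$ be its Taylor polynomial in $z$ of degree less than $e$ at that point. Then $|\Phi(q_0)-\Psi(\gamma^u+A^{-m}u)|\leq C\theta^{em}$. Consequently,
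\[
 G_m(u):=M^m\Psi(\gamma^u+A^{-m}u)\longrightarrow\Phi|_{W^u}(u)
\]
uniformly for small $u$. The identity $G_m(u)=M^iG_{m-i}(A^{-i}u)$ gives convergence for every $u$. Taking $i=\min\{m,\lceil C\log(2+|u|)\rceil\}$ gives the polynomial bound. Finally, express $\phi$ as a combination of the entries of $\Phi|_{W^u}$.
\end{proof}

Let $S\subset\Sigma$ be the smallest analytic set containing the supports of all the $\wh a_{\phi,\psi}$. It is nonempty. Since $a_{\phi,\psi}\circ A=a_{\phi\circ A,\psi\circ A}$ and $B$ is bijective on $\wh\Gamma_0$, we have $BS=S$.

\begin{proposition}\label{prop:translations}
We have $\dim S+\dim_\R T\geq2n$.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $S$. By Lemma~\ref{lem:subtori} it is a torsion coset, and we may assume that $BZ=Z$. Let $\Gamma'$ be the annihilator of $Z$ in $\Gamma_0$, and let $V'$ be its span. Then $A\Gamma'=\Gamma'$ and $\dim V'+\dim V_1=2n-\dim Z$. It suffices to prove that $V'\subset\ft$.

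\smallskip\noindent\emph{Step 1: localization.}
By minimality of $S$, the support of some $\wh a_{\phi_0,\psi_0}$ contains a point of $Z$ lying on no other component. Hence there is a smooth function $\kappa=\sum_{\delta\in\Gamma_0}\kappa_\delta\rho(\delta)$, whose support meets $S$ only in $Z$, with $\kappa\,\wh a_{\phi_0,\psi_0}\neq0$. Multiplying $\kappa$ by a character, and translating $\phi_0,\psi_0$ by elements of $V_1\subset\ft$, we can arrange that
\begin{equation}\label{eq:nonzero}
 \sum_\delta\kappa_\delta\,a_{\phi_0,\psi_0}(\delta)\neq0.
\end{equation}
For $\gamma\in\Gamma_0$ and $\phi\in\cA^u$, define
\begin{align*}
 \ell_{m,\gamma}(\phi)&=\sum_\delta\kappa_\delta\,a_{\phi,\psi_0\circ A^m}(\gamma+A^{-m}\delta)\\
 &=\sum_\delta\kappa_\delta\,j(\gamma+A^{-m}\delta)\,\psi_0(-A^m\gamma^s-\delta^s)\,\phi(\gamma^u+A^{-m}\delta^u).
\end{align*}
As a function of $\gamma$, this has Fourier transform supported in $S\cap B^m(\operatorname{supp}\kappa)\subset Z$. It is thus polynomial on cosets of $\Gamma'$, of degree bounded independently of $m$.

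Let $\alpha>0$ be a H\"older exponent of $z$ as a function on $V^u$. By Lemma~\ref{lem:j} and the rapid decay of $\kappa_\delta$,
\begin{equation}\label{eq:upper}
 \ell_{m,\gamma}(\phi)=O(\theta^{\alpha em})\qquad\text{if $\phi$ vanishes to order $e$ at $\gamma^u$.}
\end{equation}

Now fix $\gamma$ with $\gamma^s$ small, and apply Lemma~\ref{lem:approx} to $\phi_0$. By dominated convergence, $\ell_{m,\gamma}(\phi_m)$ tends to $j(\gamma)$ times the sum \eqref{eq:nonzero}. Thus, for some $i$, we have $|\ell_{m,\gamma}(\Psi_i)|\geq C^{-1}\Lambda^{-m}$ along a subsequence.

Choose $e>\deg\Psi_i$ with $\Lambda\theta^{\alpha e}<1$. Let $s_m$ be the largest modulus of a coefficient of the polynomials $t\mapsto\ell_{m,\gamma+t}(z^\nu)$ on $\Gamma'$, for $|\nu|<e$. Along our subsequence, $s_m\geq C^{-1}\Lambda^{-m}$. Pass to a further subsequence on which these polynomials, divided by $s_m$, converge. By Taylor's formula and \eqref{eq:upper}, the limit
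\[
 \ell_t(\phi)=\lim s_m^{-1}\ell_{m,\gamma+t}(\phi)
\]
exists for all $t\in\Gamma'$ and $\phi\in\cA^u$. It is polynomial in $t$ and is not identically zero in $(t,\phi)$. It vanishes whenever $\phi$ vanishes to order $e$ at $\gamma^u+t^u$.

\smallskip\noindent\emph{Step 2: every $\phi\in\cA^u$ is polynomial along $V'^u$.}
We recover the support of $\ell_t$ from its moments, as in Prony's method. Choose $\phi'$ with $\ell_t(\phi')\not\equiv0$, and put $g(t)=\phi(\gamma^u+t^u)$. Let $\C[t]$ be the ring of polynomials on $V'$. Let $\mathcal N$ be the $\C[t]$-module generated by the sequence $(\ell_t(\phi'\phi^r))_{r\geq0}$ and its images under powers of the shift $\mathsf S$.

Every element of $\mathcal N$, evaluated at $t\in\Gamma'$, is killed by $(\mathsf S-g(t))^e$. It is therefore determined by its first $e$ terms. So $\mathcal N$ embeds in $\C[t]^e$ and is finitely generated, of some rank $r_0\geq1$. The trace of $\mathsf S$ on $\mathcal N\otimes\C(t)$ is integral over $\C[t]$, and hence is a polynomial $P$. For $t\in\Gamma'$ outside the zero set of a nonzero polynomial $Q$, a basis specializes to a basis of a shift-invariant space on which $\mathsf S-g(t)$ is nilpotent. Hence $Q\cdot(r_0g-P)$ vanishes on $\Gamma'$. By Lemma~\ref{lem:slab} it vanishes on $V'$, and $g$ is a polynomial.

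Thus $\phi$ is polynomial on $\gamma^u+V'^u$, of degree at most its order of growth. Applying powers of $A$ removes the restriction on $\gamma^s$. By density the conclusion holds on $u+V'^u$ for all $u\in V_0^u$. It then holds for all $u\in V^u$, because translations by $V_1^u$ preserve $\cA^u$.

\smallskip\noindent\emph{Step 3: recurrence.}
Let $\mathcal P\subset\cA^u$ be the space of functions that are $O((1+|u|)^N)$, with $N$ so large that $\mathcal P$ contains the coordinates $z_i$. Fix $v\in V'^u$. By Step 2, the translates $\mathcal P_r=\{\phi(\cdot+rv):\phi\in\mathcal P\}$, $r\in\R$, span a finite-dimensional space of continuous functions, on which translation along $v$ is unipotent. These functions satisfy the same growth bound. As $r\to\infty$, the spaces $\mathcal P_r$ converge in the Grassmannian to a space $\mathcal P_\infty$ invariant under translation along $v$.

Choose $r_i\to\infty$ and $\gamma_i\in\Gamma$ with $v_i=r_iv-\gamma_i\to0$. An element of $\mathcal P_{r_i}$, viewed as a function of the point $u+v_i$, is holomorphic on the leaf $v_i+V^u$. These leaves converge locally to $W^u$ as complex submanifolds. Hence the elements of $\mathcal P_\infty$ are holomorphic on $W^u$. Thus $\mathcal P_\infty\subset\mathcal P$, and equality holds by dimension.

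It follows that translation by $v$ is holomorphic on $W^u$. It is then holomorphic on the dense family of leaves $\Gamma_\infty+V^u$, and on every unstable leaf by taking limits. The translations that are holomorphic along all unstable leaves form a closed set containing $\Gamma+V'^u$. By Lemma~\ref{lem:slab}, this set contains $V'$.

Lemmas~\ref{lem:j} and~\ref{lem:approx} and the three steps apply equally to $F^{-1}$, with the two foliations exchanged, because $A\Gamma_0=\Gamma_0$. So translations by $V'$ are also holomorphic along stable leaves. By the Cauchy estimates they are uniformly smooth along both foliations, and therefore smooth by Journ\'e's theorem \cite{Jou}. Their derivatives are complex linear on $E^s$ and on $E^u$. Hence $V'\subset\ft$.
\end{proof}

\subsection{The induction}
A continuous action of a Lie group by smooth diffeomorphisms is smooth \cite{BM}. We may therefore regard $\ft$ as a real space of commuting holomorphic vector fields on $X$. Let $J$ denote the complex structure.

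\begin{proposition}\label{prop:complex}
We have $\ft\neq0$ and $J\ft=\ft$.
\end{proposition}

\begin{proof}
If $\ft=0$, then $f$ is invertible. Lemma~\ref{lem:vanishing} gives $\dim S<2n$, contrary to Proposition~\ref{prop:translations}.

Put $\Gamma_T=2(\Gamma\cap\ft)$ and $Y=\Gamma_T^\perp$. We first show that $\Sigma\subset Y$. The action of $\ft$ on $\wt X$ lifts naturally to $\cE$, and agrees on $\Gamma_T$ with the deck action; the factor $2$ accounts for the square root of $K_X$. For a $T$-invariant metric, $\ft$ acts unitarily on the harmonic forms in each $\Omega_\rho$. Elliptic estimates show that the set of all its weights, as $\rho$ varies, is bounded in $\ft^*$. By \eqref{eq:pullback}, this set is mapped onto itself by the transpose of $A$. Hyperbolicity forces all weights to be zero. So every $\rho\in\Sigma$ is trivial on $\Gamma_T$.

Next let $\mathfrak a=\ft+J\ft$, and let $\mathfrak n_x$ be the kernel of evaluation $\mathfrak a\to T_xX$. On the open dense invariant set where its dimension is minimal, $x\mapsto\mathfrak n_x$ is a continuous equivariant map to a Grassmannian. The recurrent points of a projective transformation lie in a closed set on which it acts isometrically. Haar measure on $V/\Gamma$ is mixing and has full support, so $\mathfrak n_x$ is constant on this open set. It is then zero there. Move $p$ to a periodic point of this set and pass to an iterate. This does not change $T$, $\Sigma$ or $c$, and the preceding results apply at the new point. We may thus assume that $\mathfrak n_p=0$.

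Suppose that $J\ft\neq\ft$. By symmetry, assume that $J\ft^u\neq\ft^u$. Choose a real functional $\xi\in V^*$ that is nonzero on $\ft^u$ and vanishes on $\ft^s$ and on $\ft^u\cap J\ft^u$. Its restriction to $\ft^u$ extends complex linearly to $\ft^u+J\ft^u$. The fields in this space are tangent to $W^u$, commute, and are determined by their values at $p$. Straightening them, we find a holomorphic germ $\zeta$ on $W^u$ with $v\zeta=\xi(v)$ for all $v\in\ft^u$.

Decompose $\ft^u$ and the Taylor series of $\zeta$ according to the moduli of the eigenvalues. A field of modulus $\lambda$ sends a component of modulus $\mu$ to one of modulus $\mu/\lambda$. The equations $v\zeta=\xi(v)$ therefore persist when $\zeta$ is replaced by its component in $\cA^u_\Lambda$, for $\Lambda>\|A\|$. So we may take $\zeta\in\cA^u$. The function
\[
 b(\gamma)=\zeta(\gamma^u)-\xi(\gamma)
\]
is then $\Gamma_T$-invariant.

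Let $a=a_{\phi,\psi}$. Applying Lemma~\ref{lem:annihilator} to all the $a_{\phi\zeta^r,\psi}$, we obtain the identity of formal power series in $\varepsilon$
\[
 \sum_\delta c_\delta\,e^{i\varepsilon\xi(\delta)}\,(ae^{i\varepsilon b})(\gamma+\delta)=0.
\]
Equivalently, $c(\rho e^{i\varepsilon\xi})\,U=0$, where $U$ is the coefficientwise Fourier transform of $ae^{i\varepsilon b}$. Since $\Sigma\subset Y$, the function $a$ is polynomial of degree less than some $N$ on the cosets of $\Gamma_T$. The same is true of every $ab^r$. Thus $I^NU=0$, where $I$ is the ideal of smooth functions vanishing on $Y$.

For $\rho\in Y$ and small real $\varepsilon\neq0$, the character $\rho e^{i\varepsilon\xi}$ is not in $Y$, so $c(\rho e^{i\varepsilon\xi})\neq0$. On each component $Y'$ of $Y$ there is therefore a first Taylor coefficient $c^{(r)}$ of $c(\rho e^{i\varepsilon\xi})$ that does not vanish identically. Near a point of $Y'$ where $c^{(r)}\neq0$, write
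\[
 c(\rho e^{i\varepsilon\xi})=\nu+\varepsilon^rw,
\]
where $\nu$ has coefficients in $I$ and $w$ is an invertible series. Then $\varepsilon^{rN}w^NU=(-\nu)^NU=0$. So $\wh a$ vanishes near this point. As $c^{(r)}$ does not depend on $a$, we conclude that $\dim S<\dim Y=2n-\dim_\R T$. This contradicts Proposition~\ref{prop:translations}.
\end{proof}

Thus $T$ is a nontrivial complex torus acting freely and holomorphically on $X$. The quotient $X'=X/T$ is a compact complex manifold homeomorphic to a torus. The map induced by $f$ is Anosov, with splitting $E^s/\ft^s\oplus E^u/\ft^u$. By induction, $X'$ is a complex torus or a point.

The principal bundle $X\to X'$ is topologically trivial, since a subtorus of $V/\Gamma$ has a complement. By the exponential sequence, its class in $H^1(X',\mathcal O(T))$ comes from $H^1(X',\mathcal O\otimes\ft)$. On a complex torus, the map $H^1(X',\ft)\to H^1(X',\mathcal O\otimes\ft)$ is onto. The bundle is therefore flat, and $X$ is a quotient of $\wt{X'}\times T$ by translations. Hence $X$ is a complex torus, and Theorem~\ref{thm:A} follows. \qed

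\section{Proof of Theorem \ref{thm:B}}

By the theorem of \cite{Zh3} quoted in the introduction, it is enough to show that $f$ is expanding. Let $\Gamma=\pi_1(X)$, now written multiplicatively, and let $F$ lift $f$ to $\wt X$. Put $\varphi(\gamma)=F\gamma F^{-1}$. The set $Q_m=\varphi^m(\Gamma)\backslash\Gamma$ has $d^m$ elements and indexes the inverse branches of $f^m$. By \eqref{eq:average}, there is a sequence of integers $m$ along which
\begin{equation}\label{eq:energy}
 \avg_{c\in Q_m}\int_K\|D(F^{-m}\circ c)\|^2\longrightarrow0
 \qquad\text{for every compact }K\subset\wt X.
\end{equation}
The first lemma is an averaged version of Franks's growth argument \cite{Fra}.

\begin{lemma}\label{lem:growth}
The group $\Gamma$ has polynomial growth.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set, with word length $|\cdot|$. Choose a small $r_0$ and finitely many points $x_i\in\wt X$ whose orbits are $r_0$-dense. For $r\in(r_0,2r_0)$ and $y\in\wt X$, take the first $i$ with $\operatorname{dist}(y,\Gamma x_i)<r$. Define $\pi_r(y)\in\Gamma$ by $\operatorname{dist}(y,\pi_r(y)x_i)<r$. The map $\pi_r$ is equivariant. For nearby $y,y'$, the values $\pi_r(y)$ and $\pi_r(y')$ are at bounded distance, and they agree outside a set of $r$ of length $O(\operatorname{dist}(y,y'))$. Subdividing a path, we get
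\[
 \int_{r_0}^{2r_0}|\pi_r(y)^{-1}\pi_r(y')|\,dr\leq C\operatorname{dist}(y,y')\qquad\text{for all }y,y'.
\]

Join a small ball to its image under each generator $s$ by an isotopy. Integrating along the isotopy and using \eqref{eq:energy}, we see that the average of $\operatorname{dist}(F^{-m}cx,F^{-m}csx)$, over $c\in Q_m$ and $x$ in the ball, tends to zero. We can thus choose $m,x,r$ so that $P(\gamma)=\pi_r(F^{-m}\gamma x)$ satisfies
\[
 \avg_{c\in Q_m}|P(c)^{-1}P(c\gamma)|\leq\tfrac12|\gamma|
\]
for all generators $\gamma$. The triangle inequality extends this to all $\gamma\in\Gamma$.

We also have $P(\varphi^m(g)\gamma)=gP(\gamma)$. Write representatives of $Q_{mi}$ as $\varphi^m(g)c$, with $g$ and $c$ running over representatives of $Q_{m(i-1)}$ and $Q_m$. Induction on $i$ gives
\[
 \avg_{c\in Q_{mi}}|P^i(c)^{-1}P^i(c\gamma)|\leq2^{-i}|\gamma|,
\]
where $P^i$ is the $i$th iterate. If $|\gamma|\leq2^{i-1}$, it follows that $P^i(c\gamma)=P^i(c)$ for at least half of the cosets $c$. Hence some $c$ satisfies this equality for at least half of these $\gamma$. Each fiber of $P^i$ has $d^{mi}$ elements. The ball of radius $2^{i-1}$ therefore has at most $2d^{mi}$ elements.
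\end{proof}

The next lemma is a standard application of the method of Sibony and Wong \cite{SW}.

\begin{lemma}\label{lem:energy}
If $g_i\colon\wt X\to X$ are holomorphic and $Dg_i\to0$ in $L^2_{\mathrm{loc}}$, then $Dg_i\to0$ locally uniformly.
\end{lemma}

\begin{proof}
Work in a coordinate ball of radius $2$. By Fubini's theorem, any fixed small neighborhood of the center contains points $x_i$ with the following property: on half of the complex lines through $x_i$, the image of the unit disc has area $o(1)$. By the mean value inequality for holomorphic curves of small energy \cite[Lemma~4.3.1]{MS}, the images of the corresponding discs of radius $1/2$ have diameter $o(1)$.

Use charts of uniform size centered at $g_i(x_i)$, and let $P_r$ be a component of the homogeneous term of degree $r$ of $g_i$ at $x_i$. Cauchy's inequality gives $|P_r|\leq o(1)2^r$ on half of the unit sphere. The function $r^{-1}\log|P_r|$ on the sphere descends to an $\omega_{FS}$-plurisubharmonic function on $\mathbb P^{n-1}$, so its supremum exceeds its mean by at most a constant. Consequently $|P_r|\leq o(1)C^r$ on the whole sphere, with $C$ depending only on $n$. The Taylor series thus converges and is $o(1)$ on the ball of radius $1/(2C)$ about $x_i$. It represents $g_i$ there by analytic continuation, and the Cauchy estimates finish the proof.
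\end{proof}

By Lemma~\ref{lem:growth} and Gromov's theorem \cite{Gro}, the group $\Gamma$ is virtually nilpotent. Pass to the finite cover given by the subgroup generated by suitable powers. The map $f$ lifts and still satisfies \eqref{eq:average}. We may thus assume that $\Gamma$ is a lattice in a simply connected nilpotent Lie group $G$, and that $\varphi$ extends to an automorphism $A$ of $G$.

For a smooth closed one-form $\alpha$, condition \eqref{eq:average} gives $d^{-m}(f^m)_*\alpha\to0$ in $L^2$ along a subsequence. Since $d^{-1}f_*$ is the inverse of $f^*$ on $H^1(X,\R)$, the map $A$ is expanding on $G/[G,G]$. It is therefore expanding on $G$.

Let $H_0\colon\wt X\to G$ be continuous and $\Gamma$-equivariant. As in \cite{Shu,Fra}, the maps $A^{-m}H_0F^m$ converge uniformly to an equivariant map $H$ with $HF=AH$. This map is proper, but it is not yet known to be injective. The subgroup $\Gamma_\infty=\bigcup_mA^{-m}\Gamma$ is dense in $G$, because $A^{-1}$ is a contraction; compare \cite[Lemma~2.1]{Zh3}. It acts by the biholomorphisms $\Phi_{A^{-m}\gamma}=F^{-m}\gamma F^m$, which satisfy $H\Phi_\delta=\delta H$.

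By \eqref{eq:energy}, a diagonal argument and Lemma~\ref{lem:energy}, there are inverse branches $g_i=F^{-m_i}c_i$ with $Dg_i\to0$ locally uniformly. If $U\subset G$ is nonempty, open and relatively compact, the diameter of
\[
 g_i(H^{-1}U)=H^{-1}\bigl(A^{-m_i}(c_iU)\bigr)
\]
tends to zero. So there is a nonempty open set $U'\subset G$ such that $H^{-1}U'$ is relatively compact in a coordinate ball.

We claim that
\begin{equation}\label{eq:bounded}
 \sup\{\|D_x\Phi_\delta\|:x\in\wt X,\ \delta\in\Gamma_\infty\}<\infty.
\end{equation}
Let $K$ be compact with $\Gamma K=\wt X$. Composing on both sides with deck transformations, we may assume that $x$ and $\Phi_\delta(x)$ lie in $K$. Then $\delta$ lies in the compact set $H(K)H(K)^{-1}$. It thus suffices to find a bound near each $(x_0,g)\in\wt X\times G$. Choose $\delta_0\in\Gamma_\infty$ with $\delta_0gH(x_0)\in U'$. For all $\delta\in\Gamma_\infty$ near $g$, the map $\Phi_{\delta_0}\Phi_\delta$ sends a fixed neighborhood of $x_0$ into $H^{-1}U'$. The Cauchy estimates now give \eqref{eq:bounded}.

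Finally, every branch $F^{-m_i}c$ equals $\Phi_\delta\circ g_i$, with $\delta=A^{-m_i}(cc_i^{-1})$. Hence
\[
 \sup_{\wt X}\|DF^{-m_i}\|\leq C\sup_K\|Dg_i\|\longrightarrow0.
\]
An iterate of $f$ is therefore expanding, and so is $f$ in an adapted metric. This completes the proof of Theorem~\ref{thm:B}. \qed

\begin{thebibliography}{Zha26c}

\bibitem[AH94]{AH} N.~Aoki and K.~Hiraide, \emph{Topological theory of dynamical systems}, North-Holland, 1994.

\bibitem[BM45]{BM} S.~Bochner and D.~Montgomery, \emph{Groups of differentiable and real or complex analytic transformations}, Ann. of Math. \textbf{46} (1945), 685--694.

\bibitem[Can04]{Can} S.~Cantat, \emph{Diff\'eomorphismes holomorphes Anosov}, Comment. Math. Helv. \textbf{79} (2004), 779--797.

\bibitem[Cat04]{Cat} F.~Catanese, \emph{Deformation in the large of some complex manifolds, I}, Ann. Mat. Pura Appl. \textbf{183} (2004), 261--289.

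\bibitem[Fra70]{Fra} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 61--93.

\bibitem[Ghy95]{Ghy} \'E.~Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. \textbf{119} (1995), 585--614.

\bibitem[GL87]{GL} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987), 389--407.

\bibitem[Gro81]{Gro} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--73.

\bibitem[Jou88]{Jou} J.-L.~Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana \textbf{4} (1988), 187--193.

\bibitem[Kuc93]{Kuc} P.~Kuchment, \emph{Floquet theory for partial differential equations}, Birkh\"auser, 1993.

\bibitem[Law07]{Law} W.~Lawton, \emph{Proof of the hyperplane zeros conjecture of Lagarias and Wang}, arXiv:math/0703249.

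\bibitem[Man74]{Man} A.~Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. \textbf{96} (1974), 422--429.

\bibitem[MS04]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, Amer. Math. Soc., 2004.

\bibitem[Nov65]{Nov} S.~P.~Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Soviet Math. Dokl. \textbf{6} (1965), 921--923.

\bibitem[Par99]{Par} W.~Parry, \emph{The Liv\v sic periodic point theorem for non-abelian cocycles}, Ergodic Theory Dynam. Systems \textbf{19} (1999), 687--701.

\bibitem[RR88]{RR} J.-P.~Rosay and W.~Rudin, \emph{Holomorphic maps from $\C^n$ to $\C^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem[Shu69]{Shu} M.~Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. \textbf{91} (1969), 175--199.

\bibitem[SW80]{SW} N.~Sibony and P.-M.~Wong, \emph{Some results on global analytic sets}, Lecture Notes in Math. \textbf{822}, Springer, 1980, 221--237.

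\bibitem[WB59]{WB} H.~Whitney and F.~Bruhat, \emph{Quelques propri\'et\'es fondamentales des ensembles analytiques-r\'eels}, Comment. Math. Helv. \textbf{33} (1959), 132--160.

\bibitem[Zeg95]{Zeg} A.~Zeghib, \emph{Subsystems of Anosov systems}, Amer. J. Math. \textbf{117} (1995), 1431--1448.

\bibitem[Zha26a]{Zh1} J.~Zhang, \emph{Invariant complex structures for affine automorphisms: a cocycle viewpoint}, arXiv:2606.17794.

\bibitem[Zha26b]{Zh2} J.~Zhang, \emph{Codimension-one holomorphic Anosov diffeomorphisms}, arXiv:2609.37695.

\bibitem[Zha26c]{Zh3} J.~Zhang, \emph{Holomorphic expanding maps}, arXiv:2610.01525.

\bibitem[Zho23]{Zho} G.~Zhong, \emph{Characterization of $Q$-complex tori via endomorphisms -- an addendum to ``Int-amplified endomorphisms of compact K\"ahler spaces''}, arXiv:2309.17047.

\end{thebibliography}
\end{document}
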